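\documentclass[11pt,leqno]{amsart}

\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[parfill]{parskip}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{theorem}{section}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\V}{\mathbb V}
\newcommand{\I}{\mathcal I}
\newcommand{\MCG}{\operatorname{MCG}}
\newcommand{\Emb}{\operatorname{Emb}}
\newcommand{\SxS}{(S^2\times S^2)}
\newcommand{\cs}{\,\#\,}

\begin{document}

\title{Boundary Dehn twists often die after two stabilizations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $X$ a complete intersection surface, a simply-connected elliptic surface, or a connected sum of these, we prove that the boundary Dehn twist on punctured $X$ becomes smoothly trivial after two stabilizations by $S^2\times S^2$. In particular, the Kronheimer--Mrowka Dehn twist on $K3\cs K3$, which J. Lin showed survives one stabilization, does not survive a second. We deduce this from two results about any compact simply-connected 4-manifold whose intersection form contains two hyperbolic planes. After two stabilizations, every homotopically trivial product of Dehn twists about $(\pm2)$-spheres is smoothly trivial. If the manifold is closed, the action of the mapping class group of its double stabilization on the intersection form admits a section.
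\end{abstract}

\maketitle

\section{Background and main results}
\label{sec:intro}

All manifolds are smooth, compact and oriented. For a 4-manifold $X$, we write $\MCG(X):=\pi_0(\operatorname{Diff}^+(X,\partial))$ for its smooth mapping class group rel boundary. A 3-sphere in $X$ determines a \emph{Dehn twist} in $\MCG(X)$, which rotates the slices of a collar $[0,1]\times S^3$ by an essential loop in $SO(4)$. When $X$ is closed, we write $X^\circ$ for $X$ minus an open ball and $\delta_X\in\MCG(X^\circ)$ for the \emph{boundary Dehn twist}, the twist about a sphere parallel to $\partial X^\circ$.

If $X$ is simply-connected, every mapping class of $X$ can be made to fix a given ball, uniquely up to the twist about the boundary of that ball. Rotating one factor of $S^2\times S^2$ shows that $\delta_{S^2\times S^2}=1$. Extension by the identity therefore gives a \emph{stabilization} homomorphism $\MCG(X)\to\MCG(X\cs\SxS)$ \cite{Giansiracusa}. By work of Kreck and Quinn \cite{Kreck,Quinn,GGHKP}, extended to manifolds with boundary in \cite{OP}, a topologically trivial mapping class is killed by sufficiently many stabilizations. This applies to $\delta_X$ \cite[Theorem E]{OP}, but gives no bound on the number needed.

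The twist $\delta_X$ is trivial when $X$ is simply-connected and not spin \cite[Corollary A.5]{OP}. In the spin case, most known results assert nontriviality. Baraglia--Konno \cite{BK22} and Kronheimer--Mrowka \cite{KM} showed that $\delta_{K3}\neq1$, and the latter authors showed that the twist about the neck of $K3\cs K3$ is nontrivial. J. Lin \cite{JLin} proved that both survive one stabilization. Further nontrivial twists on complete intersections, elliptic surfaces and their connected sums were found by Baraglia--Konno \cite{BK25}, Tilton \cite{Tilton} and Konno \cite{Konno}. In the other direction, Y. Lin \cite{YLin} proved that $\delta_{K3}$ dies in the abelianization of $\MCG(K3^\circ)$, and Lindblad \cite{Lindblad} wrote $\delta_X$ as a commutator for all connected sums of complete intersection surfaces and many other manifolds. To our knowledge, no explicit number of stabilizations was known to kill even $\delta_{K3}$. We show that two are enough, however large the surfaces and however many the summands.

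\begin{theorem}[Main Theorem]\label{thm:main}
Let $X=X_1\cs\cdots\cs X_k$ with $k\geq1$, where each $X_i$ is, with either orientation,
\begin{itemize}
\item a smooth complete intersection surface in a projective space,
\item a simply-connected elliptic surface, or
\item a simply-connected smooth hyperplane section of a smooth projective threefold, with $b_2(X_i)>2$.
\end{itemize}
Then the boundary Dehn twist and the twist about the neck of each summand $X_i$ are trivial in $\MCG((X\cs2\SxS)^\circ)$.
\end{theorem}

Together with J. Lin's theorem, this gives exact answers.

\begin{corollary}\label{cor:exact}
\leavevmode
\begin{enumerate}[\upshape(a)]
\item The Kronheimer--Mrowka twist on $K3\cs K3\cs n\SxS$ is smoothly isotopic to the identity if and only if $n\geq2$.
\item For $X$ a simply-connected elliptic surface and $n\geq1$, the boundary Dehn twist on $(X\cs n\SxS)^\circ$ is nontrivial if and only if $n=1$ and $X$ is homeomorphic to $K3$.
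\end{enumerate}
\end{corollary}

Lindblad's commutators give non-spin bundles over the torus \cite[Corollary 1.2]{Lindblad}. After two stabilizations, the base can be a sphere.

\begin{corollary}\label{cor:bundle}
For $X$ as in Theorem \ref{thm:main}, there is a smooth bundle over $S^2$ with fiber $X\cs2\SxS$ and non-spin total space.
\end{corollary}

Theorem \ref{thm:main} comes from a more general result. An embedded 2-sphere $R$ of self-intersection $\pm2$ has a Dehn twist $\tau_R$, which acts on homology as the reflection in $[R]$. Such twists generate the monodromy groups of Lefschetz pencils and of isolated hypersurface singularities. Write $H$ for the intersection form of $S^2\times S^2$.

\begin{theorem}\label{thm:relations}
Let $X$ be a simply-connected 4-manifold, possibly with boundary, whose intersection form contains $H\oplus H$. Let $f\in\MCG(X)$ be a product of Dehn twists about $(\pm2)$-spheres. If $f$ is homotopic to the identity rel boundary, then $f$ is trivial in $\MCG(X\cs2\SxS)$. When $\partial X$ is empty or a homology sphere, it suffices that $f$ acts trivially on $H_2(X;\Z)$.
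\end{theorem}

For closed $X$, the hypothesis on the form says that $b^+,b^-\geq2$, and that $b_2\geq5$ if the form is odd. The theorem applies to the exotic diffeomorphisms of irreducible complex surfaces built from Dehn twists in \cite{KLMM25,YZ}. It also applies to the Seifert-fibered boundary twists of Milnor fibers in the next corollary, which have infinite order by work of Konno, J. Lin, Mukherjee and Mu\~noz-Ech\'aniz \cite{KLMM24}. By contrast, Kang, Park and Taniguchi \cite{KPT} found exotic diffeomorphisms of a contractible manifold which survive two stabilizations.

\begin{corollary}\label{cor:milnor}
Let $p,q,r\geq2$ be pairwise coprime with $\{p,q,r\}\neq\{2,3,5\}$. The boundary Dehn twist of the Milnor fiber of $x^p+y^q+z^r$, defined by the Seifert circle action, is trivial after two stabilizations.
\end{corollary}

Wall \cite{Wall} proved that if $X$ is closed, simply-connected and indefinite, then every automorphism of the intersection form of $X\cs\SxS$ is induced by a diffeomorphism. Our method shows that, after one more stabilization, these diffeomorphisms can be chosen to form a group up to isotopy.

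\begin{theorem}\label{thm:split}
Let $X$ be a simply-connected 4-manifold whose boundary is empty or a homology sphere and whose intersection form contains $H\oplus H$. Put $Z:=X\cs2\SxS$. Then $\MCG(Z)\to O(H_2(Z;\Z))$ has a homomorphic section, whose image contains the Dehn twist about every $(\pm2)$-sphere in $X$.
\end{theorem}

Sections over the image of the mapping class group were known for $K3$ \cite{BK23} and for connected sums of copies of $\mathbb P^2$ \cite{Baraglia}. They do not exist for many minimal complex surfaces \cite{BK25}. Nor do they exist for $2\mathbb P^2\cs n\overline{\mathbb P}{}^2$ with $n\geq11$ \cite{Baraglia}, which is a double stabilization, so some hypothesis on the form is needed in Theorem \ref{thm:split}.

Each remaining section is built around one proposition. Section \ref{sec:lattice} is algebraic. It shows that a group generated by suitably natural lifts of Eichler transvections is a central extension of the group of transvections, with kernel generated by two explicit elements. Section \ref{sec:wall} shows that Wall's diffeomorphisms of $X\cs2\SxS$ are such lifts. Section \ref{sec:twists} kills the two central elements, shows that the Dehn twists about $(\pm2)$-spheres lie in a finite extension of the resulting group, and deduces the statements above.

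Our proof of Theorem \ref{thm:main} needs a factorization of the boundary twist into twists about 2-spheres, and it leaves the general case open.

\begin{question}
Is $\delta_X$ trivial after two stabilizations for every simply-connected closed 4-manifold $X$?
\end{question}

\section{Lifting Eichler transvections}
\label{sec:lattice}

Fix a finite-dimensional rational vector space $\V$ with a nondegenerate symmetric bilinear form. A \emph{lattice} is a finitely generated subgroup $P\subset\V$ on which the form is integral; the form may be degenerate on $P$. A \emph{hyperbolic pair} $(e,f)$ satisfies $e\cdot e=f\cdot f=0$ and $e\cdot f=1$. The notation $P\supset H^n$ means that we have chosen orthogonal hyperbolic pairs $(e_1,f_1),\dots,(e_n,f_n)$ in $P$, spanning planes $H_1,\dots,H_n$.

For an even lattice $P$, let $\I(P)$ be the simplicial complex whose simplices are the sets $\{v_1,\dots,v_k\}\subset P$ such that all $v_i\cdot v_j$ vanish and $y\mapsto(y\cdot v_i)_i$ maps $P$ onto $\Z^k$. We call its vertices and edges the \emph{vertices} and \emph{edges of $P$}. A vertex $v$ and a vector $x\in P\cap v^\perp$ define the \emph{Eichler transvection}
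\[T(v,x)y:=y+(y\cdot v)x-(y\cdot x)v-\tfrac12(x\cdot x)(y\cdot v)v,\]
an isometry of $\V$ preserving $P$. Let $E(P)$ be the group these generate. A \emph{lifting of $E(P)$} is a group $G$ acting on $\V$ and generated by elements $t(v,x)$, acting as $T(v,x)$, such that
\begin{enumerate}[(T1)]
\item $t(v,x+y)=t(v,x)t(v,y)$ and $t(v,v)=1$,
\item $g\,t(v,x)g^{-1}=t(gv,gx)$ for all $g\in G$,
\item $t(v,w)=t(w,-v)$ for every edge $\{v,w\}$.
\end{enumerate}
The transvections themselves satisfy these relations. Relations of this kind go back to van der Kallen \cite{vdK}; see \cite{Voronetsky} for orthogonal Steinberg groups. The goal of this section is the following.

\begin{proposition}\label{pro:kernel}
Let $M\supset H^4$ be an even lattice, $G$ a lifting of $E(M)$, and $K$ the kernel of $G\to E(M)$. For $j\in\{2,3,4\}$, put
\[w_j:=t(e_1,f_j)t(f_1,e_j)t(e_1,f_j),\qquad w_j':=t(e_1,e_j)t(f_1,f_j)t(e_1,e_j).\]
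Then $K$ is central and, for each $j$, is generated by $w_j^4$ and $w_j^2(w_j')^{-2}$.
\end{proposition}

Subsection \ref{sub:trans} recalls Eichler's transitivity results and Subsection \ref{sub:simply} shows that $\I(P)$ is simply-connected. Subsection \ref{sub:shrink} uses this to shrink the lattice one basis vector at a time, and Subsection \ref{sub:split} treats the lattice $H^4$ which remains.

\subsection{Transitivity}
\label{sub:trans}

Adding a multiple of one vertex of a simplex to another gives a simplex. Hence, if $P\supset H^k$, $\sigma=\{e_1,\dots,e_k\}$ and $P_\sigma:=P\cap(H^k)^\perp$, the simplices of the link of $\sigma$ are the subsets of
\begin{equation}\label{eq:link}
P\cap\sigma^\perp=\Z\sigma\oplus P_\sigma
\end{equation}
which project bijectively to simplices of $\I(P_\sigma)$. Let $E_i(P)$ be the group generated by $T(e_i,x)$ and $T(f_i,x)$ for $x\in P\cap H_i^\perp$. The next lemma is classical; compare \cite[Section 3]{GHS}.

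\begin{lemma}\label{lem:eichler}
Let $P$ be an even lattice.
\begin{enumerate}[\upshape(a)]
\item Let $v$ be a vertex and let $\eta,\eta'\in\V$ satisfy $\eta\cdot v=\eta'\cdot v=1$, $\eta\cdot\eta=\eta'\cdot\eta'$ and $\eta'-\eta\in P$. Then $T(v,x)\eta=\eta'$ if and only if $x\equiv\eta'-\eta$ modulo $\Z v$.
\item Every vector of $\V$ can be moved into $H_1^\perp$ by $E_1(H_1\oplus H_2)$.
\item If $P\supset H^2$, then $E_1(P)$ is transitive on the vertices of $P$.
\item If $P\supset H^{k+1}$, then $E(P)$ is transitive on ordered simplices with $k$ vertices and on $k$-tuples of orthogonal hyperbolic pairs.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We have $T(v,x)\eta\equiv\eta+x$ modulo $\Q v$, and a vector in $\eta'+\Q v$ is determined by its square.

(b) Write the component $ae_1+bf_1+ce_2+df_2$ of the vector as the matrix $\left(\begin{smallmatrix}c&a\\-b&d\end{smallmatrix}\right)$. The four transvections $T(u,u')$ with $u\in\{e_1,f_1\}$ and $u'\in\{e_2,f_2\}$ act as the elementary row and column operations, which diagonalize any matrix.

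(c) By (b), we may assume that the vertex $v$ is orthogonal to $H_1$. Choose $x\in P\cap H_1^\perp$ with $x\cdot v=-1$. Then $T(e_1,x)v=v+e_1=T(f_1,v)e_1$.

(d) Move the first vertex to $e_1$. By \eqref{eq:link} and induction, the others can be moved to vectors $e_i+m_ie_1$, and then to $e_i$ by $T(e_1,\sum_{i\geq2} m_if_i)$. For hyperbolic pairs, move the first pair to $(e_1,f_1)$ by (c) and (a), and induct.
\end{proof}

By (a) and (T1), the subgroup $\{t(v,x)\}_x$ of a lifting acts faithfully on $\V$ for each vertex $v$.

\subsection{Simple connectivity}
\label{sub:simply}

Complexes like $\I(P)$ are familiar from homological stability \cite{Charney}. We obtain the range we need by Maazen's method of Euclidean division \cite{Maazen}. For $\xi\in\V$, let $\I(P,\xi)$ be the full subcomplex of $\I(P)$ on the vertices orthogonal to $\xi$.

\begin{lemma}\label{lem:connected}
The complex $\I(P,\xi)$ is nonempty if $P\supset H^2$. It is connected and contains an edge if $P\supset H^3$.
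\end{lemma}

\begin{proof}
By Lemma \ref{lem:eichler}(b), we may choose the hyperbolic basis of $H^n$ so that $\xi$ is orthogonal to $H_1,\dots,H_{n-1}$. This proves the first claim. If $n=3$, then $E_1(H_1\oplus H_2)$ acts on $\I(P,\xi)$. Each of its generators fixes a vertex of the cycle $e_1,e_2,f_1,f_2$, so it preserves the component of this cycle. It also moves any vertex to one orthogonal to $H_1$, and such a vertex is adjacent to $e_1$.
\end{proof}

\begin{lemma}\label{lem:simply}
If $P\supset H^4$, then $\I(P)$ is connected and simply-connected.
\end{lemma}

\begin{proof}
Connectedness follows from Lemma \ref{lem:connected}. We claim that, for $\xi,\eta\in P$, every edge loop in $\I(P,\xi)$ is freely homotopic in $\I(P,\xi)$ to a loop whose vertices are orthogonal to $\eta$. Apply this with $(\xi,\eta)=(0,e_1)$ and then with $(\xi,\eta)=(e_1,f_1)$. The resulting loop lies in $H_1^\perp$, hence in the link of $e_1$, so it is contractible.

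To prove the claim, call $|v\cdot\eta|$ the height of $v$, and let $h>0$ be the largest height on the loop. We show how to decrease $h$. By Lemma \ref{lem:eichler}(d), every vertex or edge $\sigma$ has a decomposition \eqref{eq:link}, in which $P_\sigma$ contains three or two hyperbolic planes respectively.

Suppose that both ends of an edge $\sigma=\{v,w\}$ of the loop have height $h$. Choose a vertex of $\I(P_\sigma,\xi)$, add a multiple of $v$ to make its height less than $h$, and insert it between $v$ and $w$. We may thus assume that the neighbors $w,w'$ of each vertex $v$ of height $h$ have smaller height. Join the projections of $w$ and $w'$ by a path of positive length in $\I(P_{\{v\}},\xi)$. Adding multiples of $v$ to its vertices gives a path from $w$ to $w'$ in the link of $v$ in $\I(P,\xi)$, with all heights less than $h$. Substituting this path for $w,v,w'$ removes $v$.
\end{proof}

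\subsection{Shrinking the lattice}
\label{sub:shrink}

Let $M$ and $G$ be as in Proposition \ref{pro:kernel}. For $H^4\subset P\subset M$, let $G_P\subset G$ be generated by the $t(v,x)$ with $v$ a vertex of $P$ and $x\in P\cap v^\perp$. Adjoining the vectors of a basis of $M\cap(H^4)^\perp$ one at a time gives a chain of lattices from $H^4$ to $M$. Let $P'\subset P=P'+\Z z$ be one step of this chain. Choose $\xi\in\V$ with $\xi\cdot P'=0$ and $\xi\cdot z=1$, and put
\[v_0:=z+e_1-\tfrac12(z\cdot z)f_1.\]
Then $P'=P\cap\xi^\perp$, and $v_0$ is a vertex of $P$ with $\xi\cdot v_0=1$.

\begin{lemma}\label{lem:shrink}
The stabilizer of $\xi$ in $G_P$ is $G_{P'}$.
\end{lemma}

\begin{proof}
Put $\Omega:=G_P/G_{P'}$, and for $\omega=gG_{P'}$ put $\bar\omega:=g\xi$. We must show that $\omega\mapsto\bar\omega$ is injective. The vectors $\bar\omega$ have the same square and are congruent modulo $P$. For a vertex $v$ of $P$, put
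\[U_v:=\{t(v,x)\mid x\in P\cap v^\perp\},\quad\Omega_v:=\{\omega\mid\bar\omega\cdot v=1\},\quad F_v:=\Omega_v/U_v.\]
By Lemma \ref{lem:eichler}(a),
\begin{equation}\label{eq:orbits}
\text{each $U_v$-orbit in $\Omega_v$ maps bijectively to $\{\eta\in G_P\xi\mid\eta\cdot v=1\}$.}
\end{equation}
We will assemble the sets $F_v$ into a covering space of $\I(P)$.

\emph{Step 1: if $\{v,w\}$ is an edge, two points of $\Omega_v\cap\Omega_w$ in the same $U_v$-orbit are in the same $U_w$-orbit.} Let the points be $\omega$ and $t(v,x)\omega$. Since both lie in $\Omega_w$, we have $x\cdot w=0$. After adding a multiple of $v$ to $x$, we also have $x\cdot\bar\omega=0$. Put $d:=v-w$ and $q:=\frac12x\cdot x$. We claim that
\begin{equation}\label{eq:sum}
t(v,x)=t(w,x-qd)\,t(d,x).
\end{equation}
The two sides act in the same way on $\V$, by direct substitution. Since $\{w,d\}$ is an edge, there is $y\in P\cap d^\perp$ with $y\cdot w=-1$. Then $g:=t(d,y)$ takes $w$ to $v$, and $x':=g^{-1}x$ lies in $x+\Z d$. The element $t(w,x')$ fixes $d$ and so normalizes $U_d$. Therefore
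\[t(v,x)=g\,t(w,x')g^{-1}\in t(w,x')U_d=t(w,x-qd)U_d,\]
where the last equality uses $t(w,d)\in U_d$, which is (T3). As $U_d$ acts faithfully, \eqref{eq:sum} follows.

Now $d$ is a vertex of $P\cap\bar\omega^\perp$, because a vector of $P$ pairing to $1$ with $d$ can be moved into $\bar\omega^\perp$ by adding a multiple of $v$. By (T2), $t(d,x)$ then lies in the conjugate of $G_{P'}$ which stabilizes $\omega$. So \eqref{eq:sum} gives $t(v,x)\omega\in U_w\omega$.

\emph{Step 2: the covering space.} The vector $\xi$ pairs to $1$ with each vertex of the triangle $\{v_0,v_0+e_3,v_0+e_4\}$. By Lemma \ref{lem:eichler}(d), for every edge or triangle, some vector of $G_P\xi$ pairs to $1$ with all its vertices. By \eqref{eq:orbits} and Step 1, each edge $\{v,w\}$ thus gives a bijection $F_v\to F_w$, taking $U_v\omega$ to $U_w\omega$ for $\omega\in\Omega_v\cap\Omega_w$. These bijections compose to the identity around each triangle.

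Let $F\subset\prod_vF_v$ be the set of families compatible with all these bijections. By Lemma \ref{lem:simply}, each projection $F\to F_v$ is bijective. The group $G_P$ acts on $F$. Each $U_v$ acts trivially on $F_v$ and hence on $F$, so $G_P$ acts trivially on $F$.

\emph{Step 3: the full subcomplex $\mathcal J\subset\I(P)$ on the vertices with $\xi\cdot v=1$ is connected.} A vertex $v$ of $\mathcal J$ orthogonal to $H_4$ is joined in $\mathcal J$ to every $v+me_4$ and $v+mf_4$, by changing $m$ one unit at a time. The group $E_4(P')$ acts on $\mathcal J$, and its generators take $v_0$ to vertices $v_0+me_4$ or $v_0+mf_4$. It therefore preserves the component of $v_0$. By Lemma \ref{lem:eichler}(b), it moves any vertex of $\mathcal J$ to a vertex $v$ orthogonal to $H_4$. Finally, $T(f_4,v-v_0)\in E_4(P')$ takes $v_0+e_4$ to $v+e_4$, so $v$ lies in the component of $v_0$.

\emph{Step 4.} Given $\omega\in\Omega$, choose $v$ with $\omega\in\Omega_v$, and let $\ell(\omega)\in F$ be the family with component $U_v\omega$ in $F_v$. By Step 3, translated by $G_P$, this does not depend on $v$. So $\ell$ is equivariant. Since $G_P$ is transitive on $\Omega$ and trivial on $F$, the map $\ell$ is constant. Thus each $\Omega_v$ is a single $U_v$-orbit, and \eqref{eq:orbits} gives the required injectivity.
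\end{proof}

The same chain of lattices gives a generation statement, versions of which are well known \cite{GHS}. Put $P^\vee:=\{\eta\in\V\mid\eta\cdot P\subset\Z\}$, and let $\widetilde O(P)\supset E(P)$ be the group of isometries of $\V$ which preserve $P$ and act trivially on $P^\vee/P$.

\begin{lemma}\label{lem:generation}
If $M\supset H^4$ is even, then $\widetilde O(M)=E(M)\cdot O(H_2)$.
\end{lemma}

\begin{proof}
Let $P'\subset P$ be as above and $g\in\widetilde O(P)$. By parts (c) and (a) of Lemma \ref{lem:eichler}, we may multiply $g$ by elements of $E(P)$ to arrange first $gv_0=v_0$ and then $g\xi=\xi$. Since $(P')^\vee=P^\vee+\Q\xi$ and $P'=P\cap\xi^\perp$, we then have $g\in\widetilde O(P')$. By induction we reach $\widetilde O(H^4)=O(H^4)$. Lemma \ref{lem:eichler}(d) now lets us arrange that $g$ is the identity on $H_1\oplus H_3\oplus H_4$.
\end{proof}

\subsection{The split lattice}
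\label{sub:split}

We use the following theorem of Wardlaw and Behr \cite{Wardlaw,Behr}. The simply-connected Chevalley group of type $D_4$ over $\Z$ is presented by generators $x_\alpha$ indexed by the roots, the Chevalley commutator relations for pairs of non-opposite roots, and the relation $w_\alpha^4=1$ for one root $\alpha$, where $w_\alpha:=x_\alpha x_{-\alpha}^{-1}x_\alpha$. This group is the integral spin group of $H^4$. Its map to $O(H^4)$ has kernel of order two, generated by $w_\alpha^2w_\beta^{-2}$ for $\alpha=\epsilon_1-\epsilon_j$ and $\beta=\epsilon_1+\epsilon_j$.

\begin{proof}[Proof of Proposition \ref{pro:kernel}]
The kernel $K$ is central by (T2), and lies in $G_{H^4}$ by repeated use of Lemma \ref{lem:shrink}. By Lemma \ref{lem:eichler}(c), the group $G_{H^4}$ is generated by the $t(a,b)$, where $a$ and $b$ are standard basis vectors in different planes $H_i$. Give $e_i$ and $f_i$ the weights $\epsilon_i$ and $-\epsilon_i$. By (T3), we have up to inversion one generator for each root of $D_4$, and it acts as the corresponding root element.

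If $t(a,b)$ and $t(c,d)$ belong to non-opposite roots, then one of $a,b$, say $a$, is orthogonal to both $c$ and $d$. Then (T1) and (T2) give
\[t(c,d)\,t(a,b)\,t(c,d)^{-1}=t(a,b)\,t(a,d)^{b\cdot c}\,t(a,c)^{-b\cdot d},\]
which is the Chevalley commutator relation. For a suitable choice of signs, $w_j$ and $w_j'$ are the elements $w_\alpha$ and $w_\beta$ above. So $K$ is normally generated in $G_{H^4}$ by $w_j^4$ and $w_j^2(w_j')^{-2}$. Being central, it is generated by them.
\end{proof}

\section{Wall's diffeomorphisms}
\label{sec:wall}

Let $X$ be a simply-connected 4-manifold such that $L:=H_2(X;\Z)$ contains orthogonal hyperbolic planes $H_3,H_4$. Form $Z:=X\cs2\SxS$ by replacing two interior balls with copies $W_1,W_2$ of $\SxS^\circ$. Let $A_i,B_i\subset W_i$ be the two factor spheres, with classes $e_i,f_i$.

Let $\widehat Z$ be the double of $Z$, or $Z$ itself if it is closed, and put $\V:=H_2(\widehat Z;\Q)$. Extension by the identity gives an action of $\MCG(Z)$ on $\V$. The group $H_2(Z;\Z)$ is free and $Z$ is a retract of $\widehat Z$, so $H_2(Z;\Z)$ is a lattice in $\V$. Let $L_0\subset L$ consist of the classes of even square, and put
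\[M:=L_0\oplus H_1\oplus H_2\supset H^4.\]
Let $D_1\subset\MCG(Z)$ consist of the classes with a representative which is the identity on $W_2$. Define $D_2$ in the same way using $W_1$.

\begin{proposition}\label{pro:lifting}
There is a subgroup $G\subset\MCG(Z)$ which is a lifting of $E(M)$ and is normalized by $D_1$ and $D_2$. For $a\in\{e_1,f_1\}$, it satisfies $t(a,x)\in D_1$ for all $x\in L_0$, and $\phi\,t(a,x)\phi^{-1}=t(a,\phi x)$ for all $\phi\in D_2$ and $x\in M\cap a^\perp$.
\end{proposition}

Subsection \ref{sub:push} attaches a group of lifted transvections to an embedded sphere. The main task is then to choose, equivariantly, one isotopy class of spheres for each vertex of $M$. We check this on small configurations in Subsection \ref{sub:small}, and pass to all of $\I(M)$ in Subsection \ref{sub:standard}. Spheres are oriented, and equations between spheres are understood up to ambient isotopy.

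\subsection{Pushing a circle}
\label{sub:push}

Call a sphere $S$ in the interior of $Z$ \emph{admissible} if it has trivial normal bundle and meets another such sphere transversely in one point. Its class $s$ is then a vertex of $M$, and its complement is simply-connected. Surgery on $S$ replaces $\nu S=D^2\times S^2$ with $\nu C=S^1\times D^3$. It produces a simply-connected manifold $Y$ containing a framed circle $C$, and $H_2(Y;\Z)=(H_2(Z;\Z)\cap s^\perp)/\Z s$.

A diffeomorphism of $Y$ which is the identity on $\nu C$ induces a diffeomorphism of $Z$ which is the identity on $\nu S$. Let $U(S)\subset\MCG(Z)$ be the subgroup induced by those which are isotopic to the identity of $Y$, by an isotopy that may move $C$. The parametrization of $\nu S$ is unique up to isotopy, since $\operatorname{Diff}^+(S^2)$ and $\operatorname{Map}(S^2,SO(2))$ are connected. So $U(S)$ depends only on the isotopy class of $S$.

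These are the diffeomorphisms used by Wall \cite{Wall}, who computed their action on homology. To see that this action determines them, we use a theorem of Kosanovi\'c \cite{Kosanovic1}, based on work of Dax: for a simply-connected 4-manifold $Y$, the map $\pi_1\Emb(S^1,Y)\to H_2(Y;\Z)$ sending a loop of circles to the torus it sweeps out is an isomorphism. See also \cite{Kosanovic2} for framed circles.

\begin{lemma}\label{lem:push}
The action on $\V$ maps $U(S)$ isomorphically onto the group $\{T(s,x)\mid x\in M\cap s^\perp\}$.
\end{lemma}

\begin{proof}
By isotopy extension, $U(S)$ is a quotient of $\pi:=\pi_1\Emb(S^1\times D^3,Y)$. Restriction to the core circle has fiber homotopy equivalent to $\operatorname{Map}(S^1,SO(3))$, so there is an exact sequence
\[\Z/2\to\pi\to H_2(Y;\Z)\to\Z/2.\]
The last map evaluates $w_2$ on the swept torus, so it is $x\mapsto x\cdot x$. The first group is generated by a full rotation of $D^3$. This induces the diffeomorphism of $Z$ which rotates the $S^2$ factor across a collar of $\partial\nu S=S^1\times S^2$. That diffeomorphism is isotopic to the identity, because the loop of rotations extends over $D^2\times S^2$. Hence $U(S)$ is a quotient of $(M\cap s^\perp)/\Z s$.

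Let $\phi\in U(S)$ come from the class $x$. A class $y\in H_2(\widehat Z;\Z)$ orthogonal to $s$ is represented by a cycle missing $\nu S$. The track of this cycle under the isotopy of $Y$ meets $C$ algebraically $\pm y\cdot x$ times, and a meridian of $C$ is a parallel copy of $S$. With the appropriate orientation of $C$, we get $\phi y=y-(y\cdot x)s$. So $\phi$ agrees with $T(s,x)$ on $s^\perp$. An isometry fixing $s^\perp$ pointwise is the identity, so $\phi$ acts as $T(s,x)$. Finally, $T(s,x)$ determines $x$ modulo $\Z s$.
\end{proof}

Write $t(S,x)$ for the element of $U(S)$ acting as $T(s,x)$. It fixes $S$, is additive in $x$, and satisfies
\begin{equation}\label{eq:natural}
g\,t(S,x)g^{-1}=t(gS,gx)\qquad\text{for all }g\in\MCG(Z).
\end{equation}
Carrying out the construction in the complement of $W_2$ or $W_1$ shows that
\begin{equation}\label{eq:support}
t(A_i,x),\ t(B_i,x)\in D_i\qquad\text{for }x\in L_0.
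\end{equation}

\begin{lemma}\label{lem:bulb}
If spheres $R,R'$ have the same self-intersection and each meets the admissible sphere $S$ transversely in one positive point, then $t(S,[R']-[R])R=R'$.
\end{lemma}

\begin{proof}
The class $[R']-[R]$ has even square, so $u:=t(S,[R']-[R])$ is defined. By Lemma \ref{lem:eichler}(a), the spheres $uR$ and $R'$ are homologous, hence homotopic. Both meet $S$ once, since $u$ is the identity near $S$. Gabai's light bulb theorem \cite[Theorem 1.2]{Gabai} states that homotopic spheres in a simply-connected 4-manifold are ambiently isotopic if they have a common transverse sphere with trivial normal bundle.
\end{proof}

\subsection{Small configurations}
\label{sub:small}

Define
\[G:=\langle U(A_1),U(B_1),U(A_2),U(B_2)\rangle\subset\MCG(Z),\]
and let $G_i\subset G\cap D_i$ be generated by the elements \eqref{eq:support}. Note that $D_1$ fixes $A_2$ and $B_2$, while $D_2$ fixes $A_1$ and $B_1$. Part (a) of the next lemma is a form of the symmetry of the barbell diffeomorphism of Budney and Gabai \cite{BG}. Part (c) is an instance of the theorem of Auckly, Kim, Melvin, Ruberman and Schwartz \cite{AKMRS} on isotopy after one stabilization. We give direct proofs.

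\begin{lemma}\label{lem:small}
The following hold, as do the same statements with the indices $1$ and $2$ exchanged.
\begin{enumerate}[\upshape(a)]
\item If $S\in\{A_1,B_1\}$ and $S'\in\{A_2,B_2\}$ have classes $s,s'$, then $t(S,s')=t(S',-s)$.
\item $t(B_2,e_1)A_2=t(B_1,e_2)A_1$.
\item If $\phi\in D_1$ fixes the class $e_1$, then it fixes the sphere $A_1$.
\item If $g\in\MCG(Z)$ fixes the sphere $A_2$ and the class $e_1$, then it fixes $A_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Put $p:=t(S,e_3)$ and $q:=t(S',f_3)$. By \eqref{eq:support}, $p$ fixes $S'$ and $q$ fixes $S$. Applying \eqref{eq:natural} in two ways gives
\[t(S,s')=t(S,e_3-qe_3)=pqp^{-1}q^{-1}=t(S',pf_3-f_3)=t(S',-s).\]

(b) Tube $A_1$ to $A_2$ along an arc missing $B_1\cup B_2$. The resulting sphere meets each $B_i$ once, so it is isotopic to both sides by Lemma \ref{lem:bulb}.

(c) The class $\phi f_1$ lies in $L_0\oplus H_1$. After composing $\phi$ with some $t(A_1,x)$ with $x\in L_0$, we may assume that $\phi f_1=f_1$. By \eqref{eq:natural}, $\phi$ then commutes with $t(B_2,e_1)$ and with $t(A_2,-f_1)=t(B_1,e_2)$. Since it fixes $A_2$, it fixes $A_1$ by (b).

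(d) Represent $g$ by a diffeomorphism which is the identity on $\nu A_2$, and pass to the manifold $Y$ obtained by surgery on $A_2$. The surgery turns $W_2$ into a ball. By the disk theorem, our diffeomorphism of $Y$ is isotopic to one which is the identity on that ball. Hence $g=t(A_2,x)\phi$ with $\phi\in D_1$ and $x\in L_0\oplus H_1$. Since $\phi e_1\in L_0\oplus H_1$, the equation $ge_1=e_1$ forces $\phi e_1=e_1$ and $x\cdot e_1=0$. So $x=x_0+me_1$ with $x_0\in L_0$. Now $\phi$ fixes $A_1$ by (c), $t(A_2,x_0)$ does so by \eqref{eq:support}, and $t(A_2,e_1)$ does so by (a).
\end{proof}

In the next lemma, $(e_3,f_3)$ may be any hyperbolic pair in $L_0$.

\begin{lemma}\label{lem:SL3}
There is a subgroup $\Gamma\subset G$ acting on $\Z e_1\oplus\Z e_2\oplus\Z e_3$ as $SL_3(\Z)$, such that the orbit $\Gamma A_1$ contains $A_2$ and its members are determined by their homology classes.
\end{lemma}

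\begin{proof}
For distinct $i,j\in\{1,2,3\}$, put
\[x_{ij}:=t(A_i,-f_j)\ \text{ if }i\neq3,\qquad x_{ij}:=t(B_j,e_i)\ \text{ if }j\neq3.\]
By Lemma \ref{lem:small}(a), the two definitions agree when both apply. The element $x_{ij}$ acts as the elementary matrix $e_j\mapsto e_j+e_i$. For $l\in\{1,2\}$, it fixes $A_l$ if $l\neq j$ and fixes $B_l$ if $l\neq i$, by its definition and \eqref{eq:support}.

For $\{i,j,k\}=\{1,2,3\}$, we now verify the Steinberg relations
\[[x_{ij},x_{ik}]=1,\qquad[x_{ji},x_{ki}]=1,\qquad[x_{ij},x_{jk}]=x_{ik}.\]
By Lemma \ref{lem:push}, it suffices in each case to find a sphere $S$ such that one entry of the commutator fixes $S$, while the other entry and the right side lie in $U(S)$. If $i\neq3$, take $S=A_i,B_i,A_i$ in the three cases. If $i=3$, take $S=B_j,A_j,B_k$.

So $\Gamma:=\langle x_{ij}\rangle$ is a quotient of the Steinberg group $\operatorname{St}_3(\Z)$. The kernel of $\operatorname{St}_3(\Z)\to SL_3(\Z)$ is generated by $(x_{23}x_{32}^{-1}x_{23})^4$ \cite[Theorem 10.1]{Milnor}. Hence the stabilizer of $e_1$ in $\Gamma$ is generated by $x_{12},x_{13},x_{23},x_{32}$, all of which fix $A_1$. Finally, $A_2\in\Gamma A_1$ by Lemma \ref{lem:small}(b).
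\end{proof}

\subsection{A sphere for each vertex}
\label{sub:standard}

\begin{lemma}\label{lem:standard}
Taking homology classes is a bijection from the orbit $GA_1$ to the set of vertices of $M$. This orbit contains $A_2$, $B_1$ and $B_2$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:SL3}, some element of $G$ exchanges $A_1$ and $A_2$. Let $\mathcal G$ be the graph with vertex set $GA_1$ and edges $\{gA_1,gA_2\}$ for $g\in G$. Taking homology classes maps $\mathcal G$ equivariantly to the 1-skeleton of $\I(M)$. By Lemma \ref{lem:simply}, it suffices to prove the three claims below.

\emph{The graph $\mathcal G$ is connected and contains $B_1,B_2$.} By Lemma \ref{lem:eichler}(c), there is $g\in G_1$ with $ge_1=f_1$. Exchanging the factors of $S^2\times S^2$ gives $\sigma\in D_1$ with $\sigma A_1=B_1$. Lemma \ref{lem:small}(c), applied to $\sigma^{-1}g$, shows that $gA_1=B_1$. So $B_1$ is adjacent to $A_2$. Likewise $B_2$ is adjacent to $A_1$. Each generator of $G$ fixes one of these four vertices, so $G$ preserves their component.

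\emph{The map is a covering.} The neighbors of $A_2$ are the spheres $gA_1$ with $g\in G$ and $gA_2=A_2$. By Lemma \ref{lem:small}(d), they are determined by their classes. By \eqref{eq:link}, the neighbors of $e_2$ are the vectors $v+me_2$ with $v$ a vertex of $L_0\oplus H_1$. The group $G_1$ is transitive on such $v$, and $U(A_2)$ changes $m$ arbitrarily. Both groups fix $A_2$, so every neighbor of $e_2$ is attained.

\emph{Every lift of the boundary of a triangle is closed.} After applying an element of $G$, we may assume that the lift begins with the edge from $A_1$ to $A_2$. By \eqref{eq:link}, the third vertex is $v=e+m_1e_1+m_2e_2$ for a vertex $e$ of $L_0$. Complete $e$ to a hyperbolic pair in $L_0$ and apply Lemma \ref{lem:SL3} to this pair. Let $S\in\Gamma A_1$ be the sphere of class $v$. Any two of $e_1,e_2,v$ are the image of $(e_1,e_2)$ under an element of $SL_3(\Z)$. Hence any two of $A_1,A_2,S$ are the image of $(A_1,A_2)$ under an element of $\Gamma$, and so are adjacent.
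\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:lifting}]
For a vertex $v$ of $M$, let $S_v\in GA_1$ be the sphere of class $v$, and put $t(v,x):=t(S_v,x)$. These elements generate $G$. Relation (T1) follows from Lemma \ref{lem:push}, and (T2) from \eqref{eq:natural} and $gS_v=S_{gv}$. Relation (T3) holds for $(e_1,e_2)$ by Lemma \ref{lem:small}(a), and then for all edges by Lemma \ref{lem:eichler}(d).

By Lemma \ref{lem:eichler}(c) and (T2), the two subgroups $U(A_2)$ and $U(B_2)$ already generate $G$. So $D_1$ normalizes $G$, and by symmetry so does $D_2$. The last assertions follow from \eqref{eq:support} and \eqref{eq:natural}.
\end{proof}

\section{Dehn twists after two stabilizations}
\label{sec:twists}

We keep the notation of Section \ref{sec:wall}. Recall that the Dehn twist $\tau_R$ about a $(\pm2)$-sphere is supported near $R$, does not depend on the orientation of $R$, and satisfies $g\tau_Rg^{-1}=\tau_{gR}$ and $\tau_R^2=1$ in the smooth mapping class group \cite{Seidel}. The diagonal $R_i^+$ and antidiagonal $R_i^-$ of the $i$th copy of $S^2\times S^2$ are disjoint spheres of squares $2$ and $-2$, which we may take to lie in $W_i$. Let $\tau_i^\pm$ be their Dehn twists. These four involutions commute. On homology, $\tau_i^-$ exchanges $e_i$ and $f_i$, and $\tau_i^+\tau_i^-$ acts on $H_i$ as $-1$. In particular, $\langle\tau_2^+,\tau_2^-\rangle$ maps isomorphically onto $O(H_2)$.

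\begin{proposition}\label{pro:faithful}
The subgroup $\widehat G:=G\cdot\langle\tau_2^+,\tau_2^-\rangle$ of $\MCG(Z)$ maps isomorphically onto $\widetilde O(M)$. It contains $\tau_R$ for every $(\pm2)$-sphere $R\subset Z\setminus W_2$.
\end{proposition}

Note that $\widehat G$ is a subgroup because $\tau_2^\pm\in D_2$ normalize $G$. We prove the proposition in Subsection \ref{sub:kill}, deduce Theorems \ref{thm:relations} and \ref{thm:split} in Subsection \ref{sub:consequences}, and turn to boundary Dehn twists in Subsection \ref{sub:boundary}.

\subsection{Killing the central extension}
\label{sub:kill}

\begin{lemma}\label{lem:twist}
If $R\subset Z\setminus W_2$ is a sphere of square $\pm2$, then $\tau_R\in G\tau_2^\pm$, with matching signs.
\end{lemma}

\begin{proof}
Tube $R$ to a parallel copy of $A_2$ along an arc missing $\nu A_2\cup B_2$. The resulting sphere $R'$ has the same square as $R$, is disjoint from $A_2$, and meets $B_2$ once. After surgery on $A_2$, the parallel copy bounds a meridian 3-ball of the surgery circle, and this ball guides an isotopy from $R'$ to $R$. So $\tau_R\tau_{R'}^{-1}$ is isotopic to the identity in the surgered manifold. By definition, it lies in $U(A_2)$.

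The sphere $R_2^\pm$ also meets $B_2$ once. By Lemma \ref{lem:bulb}, we have $R'=uR_2^\pm$ for some $u\in U(B_2)$. Hence $\tau_{R'}=u\tau_2^\pm u^{-1}\in G\tau_2^\pm$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:faithful}]
The second assertion is Lemma \ref{lem:twist}. For the first, we use the notation of Proposition \ref{pro:kernel} and begin by showing that $K$ is trivial.

The elements $w_3$ and $w_3'$ lie in $D_1$, so Proposition \ref{pro:kernel} with $j=3$ gives $K\subset D_1$. The twists $\tau_2^\pm$ are supported in $W_2$, so they commute with $K$. They also commute with
\[\theta:=(\tau_1^+\tau_2^+)(\tau_1^-\tau_2^-),\]
which lies in $G$ by Lemma \ref{lem:twist}. Both $\theta$ and $w_2^2$ act as $-1$ on $H_1\oplus H_2$ and trivially on its orthogonal complement. So $w_2^2\in K\theta$, and $\tau_2^\pm$ commute with $w_2^2$.

On the other hand, Proposition \ref{pro:lifting} tells us how $\tau_2^\pm\in D_2$ conjugate each factor of
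\[w_2=t(e_1,f_2)t(f_1,e_2)t(e_1,f_2).\]
Conjugation by $\tau_2^-$ takes $w_2$ to $w_2'$. Conjugation by $\tau_2^+\tau_2^-$ inverts each factor, and so takes $w_2$ to $w_2^{-1}$. Therefore $w_2^2=(w_2')^2$ and $w_2^4=1$. Proposition \ref{pro:kernel} with $j=2$ now gives $K=1$.

The group $E(M)$ lies in the identity component of $O(\V\otimes\mathbb R)$, whereas the four elements of $O(H_2)$ lie in different components. So $\widehat G$ acts faithfully. Its image is $\widetilde O(M)$ by Lemma \ref{lem:generation}.
\end{proof}

\subsection{Relations and sections}
\label{sub:consequences}

\begin{proof}[Proof of Theorem \ref{thm:relations}]
We may assume that the spheres miss the balls used for stabilization. The stabilization of $f$ then lies in $\widehat G$. Either hypothesis on $f$ implies that it acts trivially on $\V$, so it is trivial by Proposition \ref{pro:faithful}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:milnor}]
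The Milnor fiber is simply-connected and is bounded by a homology sphere. Its form is even and contains the negative-definite lattice $A_2$. Its positive index is twice the geometric genus, which is nonzero outside the excluded case. So the form contains $H\oplus H$. The boundary twist acts trivially on homology. It is a power of the monodromy, and hence a product of Dehn twists about vanishing cycles; see \cite{KLMM24,KLMM25}. Apply Theorem \ref{thm:relations}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:split}]
The lattice $\Lambda:=H_2(Z;\Z)$ is unimodular, and we let $O(\Lambda)$ act trivially on $\Lambda^\perp\subset\V$. If $\Lambda$ is even, then $\widetilde O(M)=O(\Lambda)$, and Proposition \ref{pro:faithful} gives the section.

Suppose that $\Lambda$ is odd, with characteristic vector $c$. The dual of $M$ in $\Lambda\otimes\Q$ is $\Lambda\cup(\Lambda+c/2)$. An isometry of $\Lambda$ fixes the two cosets of $M$ in $\Lambda$ and permutes the other two, so $\widetilde O(M)$ has index at most two in $O(\Lambda)$. The reflection in a vector $r$ of square $-1$ changes $c/2$ by an odd multiple of $r$, so it lies outside $\widetilde O(M)$.

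Since $X$ is not spin, $X\cs\SxS\cong X\cs\mathbb P^2\cs\overline{\mathbb P}{}^2$ \cite{Wall}. Thus $Z\setminus W_2$ contains a punctured $\overline{\mathbb P}{}^2$. Its boundary twist is trivial, so complex conjugation defines an involution $\rho\in D_1$ acting as such a reflection. This involution normalizes $G$ and commutes with $\tau_2^\pm$. Hence $\widehat G\cdot\langle\rho\rangle$ is a subgroup mapping isomorphically onto $O(\Lambda)$.
\end{proof}

\subsection{Boundary Dehn twists}
\label{sub:boundary}

The link between twists about 3-spheres and twists about 2-spheres is the following form of the standard monodromy relation of a Lefschetz pencil.

\begin{lemma}\label{lem:pencil}
If $X$ is a smooth hyperplane section of a smooth projective threefold, then $\delta_X$ is a product of Dehn twists about $(-2)$-spheres in $X^\circ$.
\end{lemma}

\begin{proof}
All smooth hyperplane sections are diffeomorphic, so we may assume that $X$ belongs to a Lefschetz pencil. Blowing up the base curve gives a Lefschetz fibration over $\mathbb P^1$ with fiber $X$. A point of the base curve gives a section which misses the critical points. Its normal bundle $N$ has degree $-1$, so the clutching loop of $N$ generates $\pi_1(SO(4))$. Remove a fiberwise tubular neighborhood of the section. This leaves a family with regular fiber $X^\circ$, whose fiberwise boundary is the sphere bundle of $N$.

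Write $\mathbb P^1$ as a union of two disks, the first containing all critical values. A trivialization of $N$ over their common boundary determines a monodromy in $\MCG(X^\circ)$. For a trivialization extending over the first disk, this monodromy is the product of the Dehn twists about the vanishing cycles. For a trivialization extending over the second disk, it is the identity. The two trivializations differ by the clutching loop, so the two monodromies differ by $\delta_X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
View a punctured connected sum as $S^4$ with several balls removed and with punctured summands glued to all but one of the boundary spheres. Center the balls on the fixed 2-sphere of a rotation of $S^4$. This circle action shows that the product of the twists about all the boundary spheres is trivial. So the boundary twist of a punctured connected sum is the product of the neck twists of its summands. The neck twist of a summand $S^2\times S^2$ is trivial.

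It follows that in $(X_i\cs2\SxS)^\circ$ the boundary twist equals the neck twist of $X_i$. Each of these manifolds embeds in $(X\cs2\SxS)^\circ$ compatibly with necks, using the same two copies of $S^2\times S^2$ for every $i$. It therefore suffices to prove the theorem for a single summand $X$, whose orientation is irrelevant.

If $X$ is $S^2\times S^2$ or is not spin, then $\delta_X$ is already trivial \cite[Corollary A.5]{OP}. Suppose that $X$ is a spin hyperplane section with $b_2>2$. By Donaldson's theorems \cite{Donaldson}, a closed simply-connected spin 4-manifold with $\min(b^+,b^-)\leq1$ has $b_2\leq2$. So the form of $X$ contains $H\oplus H$, and Lemma \ref{lem:pencil} and Theorem \ref{thm:relations}, applied to $X^\circ$, give the result.

A complete intersection surface is diffeomorphic to a very ample divisor in a smooth complete intersection threefold. If it has $b_2\leq2$, then $p_g=0$, so its canonical class is a negative multiple of the hyperplane class. It is then a del Pezzo surface, and is $S^2\times S^2$ if it is spin. This settles all complete intersections, including $K3$, and hence all their connected sums.

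Finally, let $X$ be a simply-connected spin elliptic surface, of signature $-16m$ with $m\geq1$. By the theorem of Gompf \cite{Gompf} that simply-connected elliptic surfaces dissolve after one stabilization,
\begin{equation}\label{eq:dissolve}
X\cs\SxS\cong mK3\cs m\SxS.
\end{equation}
So $X\cs2\SxS$ is the double stabilization of $mK3\cs(m-1)\SxS$, which we have already treated.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:exact}]
In (a), triviality for $n\geq2$ follows from Theorem \ref{thm:main} by filling in the puncture. Nontriviality for $n=0$ and $n=1$ is proved in \cite{KM} and \cite{JLin}.

In (b), we may assume that $X$ is spin and, by Theorem \ref{thm:main}, that $n=1$. If $m\geq2$ in \eqref{eq:dissolve}, the twist is trivial by Theorem \ref{thm:main}. The case $m=1$ occurs exactly when $X$ is homeomorphic to $K3$. Then $X\cs\SxS\cong K3\cs\SxS$, and the twist is nontrivial by \cite{JLin}.
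\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:bundle}]
Put $Z:=X\cs2\SxS$. A full rotation of the ball $Z\setminus Z^\circ$ extends to an isotopy of $Z$ from the identity to the boundary twist. Follow it by an isotopy back to the identity which fixes the ball, as provided by Theorem \ref{thm:main}. We obtain a loop of diffeomorphisms fixing the center of the ball, whose derivatives there generate $\pi_1(SO(4))$. The bundle over $S^2$ clutched by this loop has a section whose normal bundle has $w_2\neq0$, so its total space is not spin.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AKMRS} D. Auckly, H. J. Kim, P. Melvin, D. Ruberman and H. Schwartz, \emph{Isotopy of surfaces in 4-manifolds after a single stabilization}, Adv. Math. 341 (2019), 609--615.

\bibitem{Baraglia} D. Baraglia, \emph{On the mapping class groups of simply-connected smooth 4-manifolds}, arXiv:2310.18819.

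\bibitem{BK22} D. Baraglia and H. Konno, \emph{On the Bauer--Furuta and Seiberg--Witten invariants of families of 4-manifolds}, J. Topol. 15 (2022), 505--586.

\bibitem{BK23} D. Baraglia and H. Konno, \emph{A note on the Nielsen realization problem for $K3$ surfaces}, Proc. Amer. Math. Soc. 151 (2023), 4079--4087.

\bibitem{BK25} D. Baraglia and H. Konno, \emph{Irreducible 4-manifolds can admit exotic diffeomorphisms}, arXiv:2412.14398.

\bibitem{Behr} H. Behr, \emph{Explizite Pr\"asentation von Chevalleygruppen \"uber $\Z$}, Math. Z. 141 (1975), 235--241.

\bibitem{BG} R. Budney and D. Gabai, \emph{Knotted 3-balls in $S^4$}, arXiv:1912.09029.

\bibitem{Charney} R. Charney, \emph{A generalization of a theorem of Vogtmann}, J. Pure Appl. Algebra 44 (1987), 107--125.

\bibitem{Donaldson} S. K. Donaldson, \emph{Connections, cohomology and the intersection forms of 4-manifolds}, J. Differential Geom. 24 (1986), 275--341.

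\bibitem{Gabai} D. Gabai, \emph{The 4-dimensional light bulb theorem}, J. Amer. Math. Soc. 33 (2020), 609--652.

\bibitem{GGHKP} D. Gabai, D. Gay, D. Hartman, V. Krushkal and M. Powell, \emph{Pseudo-isotopies of simply connected 4-manifolds}, arXiv:2311.11196.

\bibitem{Giansiracusa} J. Giansiracusa, \emph{The stable mapping class group of simply connected 4-manifolds}, J. Reine Angew. Math. 617 (2008), 215--235.

\bibitem{Gompf} R. E. Gompf, \emph{Sums of elliptic surfaces}, J. Differential Geom. 34 (1991), 93--114.

\bibitem{GHS} V. Gritsenko, K. Hulek and G. K. Sankaran, \emph{Abelianisation of orthogonal groups and the fundamental group of modular varieties}, J. Algebra 322 (2009), 463--478.

\bibitem{vdK} W. van der Kallen, \emph{Another presentation for Steinberg groups}, Indag. Math. 39 (1977), 304--312.

\bibitem{KPT} S. Kang, J. Park and M. Taniguchi, \emph{Exotic diffeomorphisms on a contractible 4-manifold surviving two stabilizations}, preprint, 2025.

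\bibitem{Konno} H. Konno, \emph{Exotic Dehn twists on sums of 4-manifolds, nuclei, and exotic structures}, arXiv:2611.04541.

\bibitem{KLMM24} H. Konno, J. Lin, A. Mukherjee and J. Mu\~noz-Ech\'aniz, \emph{The monodromy diffeomorphism of weighted singularities and Seiberg--Witten theory}, arXiv:2411.12202.

\bibitem{KLMM25} H. Konno, J. Lin, A. Mukherjee and J. Mu\~noz-Ech\'aniz, \emph{Constraints on Lefschetz fibrations with four-dimensional fibers from Seiberg--Witten theory}, arXiv:2511.00601.

\bibitem{Kosanovic1} D. Kosanovi\'c, \emph{On homotopy groups of spaces of embeddings of an arc or a circle: the Dax invariant}, Trans. Amer. Math. Soc. 377 (2024); arXiv:2111.03041.

\bibitem{Kosanovic2} D. Kosanovi\'c, \emph{On fundamental groups of spaces of framed embeddings of a circle in a 4-manifold}, arXiv:2407.06923.

\bibitem{Kreck} M. Kreck, \emph{Isotopy classes of diffeomorphisms of $(k-1)$-connected almost-parallelizable $2k$-manifolds}, Algebraic topology, Aarhus 1978, Lecture Notes in Math. 763, Springer, 1979, 643--663.

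\bibitem{KM} P. B. Kronheimer and T. S. Mrowka, \emph{The Dehn twist on a sum of two $K3$ surfaces}, Math. Res. Lett. 27 (2020), 1767--1783.

\bibitem{JLin} J. Lin, \emph{Isotopy of the Dehn twist on $K3\,\#\,K3$ after a single stabilization}, Geom. Topol. 27 (2023), 1987--2012.

\bibitem{YLin} Y. Lin, \emph{A note on the boundary Dehn twist of $K3$ surfaces}, arXiv:2506.10444.

\bibitem{Lindblad} A. Lindblad, \emph{Boundary Dehn twists are often commutators}, arXiv:2604.13194.

\bibitem{Maazen} H. Maazen, \emph{Homology stability for the general linear group}, thesis, Utrecht, 1979.

\bibitem{Milnor} J. Milnor, \emph{Introduction to algebraic $K$-theory}, Ann. of Math. Stud. 72, Princeton University Press, 1971.

\bibitem{OP} P. Orson and M. Powell, \emph{Mapping class groups of simply connected 4-manifolds with boundary}, J. Differential Geom. 131 (2025), 199--275.

\bibitem{Quinn} F. Quinn, \emph{Isotopy of 4-manifolds}, J. Differential Geom. 24 (1986), 343--372.

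\bibitem{Seidel} P. Seidel, \emph{Lectures on four-dimensional Dehn twists}, Symplectic 4-manifolds and algebraic surfaces, Lecture Notes in Math. 1938, Springer, 2008, 231--267.

\bibitem{Tilton} S. Tilton, \emph{The boundary Dehn twist on a punctured connected sum of two $K3$ surfaces is nontrivial in the smooth mapping class group}, arXiv:2511.16804.

\bibitem{Voronetsky} E. Voronetsky, \emph{Another presentation of orthogonal Steinberg groups}, arXiv:2012.12147.

\bibitem{Wall} C. T. C. Wall, \emph{Diffeomorphisms of 4-manifolds}, J. London Math. Soc. 39 (1964), 131--140.

\bibitem{Wardlaw} W. P. Wardlaw, \emph{Defining relations for certain integrally parameterized Chevalley groups}, Pacific J. Math. 40 (1972), 235--250.

\bibitem{YZ} Q. You and Z. Zhang, \emph{Exotic diffeomorphisms and the filling-in problem for complex surfaces}, arXiv:2611.37543.

\end{thebibliography}

\end{document}
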